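# An exact Gaussian min–max theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact finite-sample law of the primal–dual solution of an arbitrary convex program with a real Gaussian matrix. It is the law of the solution of Gordon's auxiliary problem, multiplied by an explicit nonnegative weight. No smoothness, strong convexity, separability or spectral condition is needed. We deduce a central limit theorem for the performance of nonsmooth M-estimators in the proportional regime, including the risk, support size and false discovery proportion of the Lasso. We also give the exact density of the complex diagonally loaded MVDR filter for arbitrary spatial covariance.

## 1. Introduction

Reed, Mallett and Brennan [1] showed that the normalized signal-to-noise ratio (SNR) of the sample minimum variance (MVDR) filter has a Beta law. Rubio, Mestre and Hachem [2] note that the distribution under diagonal loading is an unsolved problem, and they prove a central limit theorem (CLT). Their proof relies on the resolvent formula for the filter, which is lost once a sparsity penalty, an inequality constraint or a robust loss is added.

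The general question is to find the distribution of the solution of

$$\min_{w\in\mathbb R^d}F(w,Gw),\tag{1}$$

where $G$ is an $n\times d$ matrix of independent $N(0,1)$ entries and $F$ is closed, proper and convex. Covariances, signals and independent noise can be absorbed into $F$. The real form of the model in [2], with spatial covariance $\Sigma$, temporal covariance $T$, steering vector $\mathbf s$ and loading $\alpha$, is

$$F(w,q)=\tfrac12q^\top Tq+\tfrac{n\alpha}{2}w^\top\Sigma^{-1}w-\mathbf s^\top\Sigma^{-1/2}w .$$

### Previous results

*First-order theory.* The convex Gaussian min–max theorem [3–5] bounds the tails of the optimal value of (1) by twice those of an auxiliary problem driven by two Gaussian vectors. This and related methods give laws of large numbers and concentration bounds for the solution [6–9], with non-Gaussian extensions in [10, 11]. They do not identify its fluctuations.

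*Fluctuations.* Beyond quadratic problems, CLTs are known for linear functionals of debiased estimators [12] and of smooth ridge-penalized estimators [13]. I know of no earlier CLT for the risk or support size of the Lasso in the proportional regime with linear sparsity.

*Exact identities.* Integral geometry gives exact probabilities for conic programs with Gaussian data [14], and its relation to Gordon's inequality is explored in [15]. Panahi [16] proves an equality in law for perturbed sequential training algorithms. Kac–Rice formulas have been applied to empirical risk minimization at exponential precision [17].

### New results

1. Theorem 1 replaces Gordon's comparison by an identity for the law of the whole solution, for every $F$, $n$ and $d$.
2. Theorem 3 is a CLT for empirical statistics, possibly discontinuous, of separable M-estimators. Corollary 4 gives the variance of the Lasso risk in closed form.
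3. Theorem 5 gives the exact law of the complex loaded MVDR filter for independent snapshots.

Theorems 1 and 3 concern real Gaussian matrices. For complex matrices I treat only the loaded filter.

## 2. The exact theorem

The optimality conditions of (1) are

$$(p,v)\in\partial F(w,q),\qquad q=Gw,\qquad p=-G^\top v.\tag{P}$$

Here $w$ is a minimizer and $v$ is a dual solution. A solution is *nontrivial* if $w\ne0$ and $v\neq0$.

Let $h\in\mathbb R^d$ and $g\in\mathbb R^n$ be independent standard Gaussian vectors. For $w,v\ne0$, put

$$x=\frac w{|w|},\qquad y=\frac v{|v|},\qquad \kappa=g\cdot y,\qquad\lambda=h\cdot x .$$

The auxiliary problem is

$$(p,v)\in\partial F(w,q),\quad p=|v|(h-\kappa x),\quad q=|w|(g-\lambda y),\quad\kappa>0,\ \lambda>0.\tag{A}$$

These are the saddle point conditions for Gordon's function

$$|w|\,g\cdot v-|v|\,h\cdot w+\inf_q\{F(w,q)-v\cdot q\}.$$

The conditions $\kappa,\lambda>0$ make this function convex in $w$ and concave in $v$ through the saddle point.

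Nontrivial solutions of both problems lie in the deterministic set

$$\Gamma=\{(w,q,p,v):(p,v)\in\partial F(w,q),\ w\cdot p+q\cdot v=0,\ w\ne0,\ v\ne0\}.$$

Define the *profile* of a point of $\Gamma$ by

$$\pi(w,q,p,v)=(x,y,\bar p,\bar q),\qquad \bar p=p/|v|,\quad\bar q=q/|w| .$$

Whether a point of $\Gamma$ solves (P), or solves (A), depends only on its profile.

**Theorem 1.** *Let $F$ be any closed proper convex function on $\mathbb R^d\times\mathbb R^n$.*

**(a)** *Almost surely, all nontrivial solutions of (P) have the same profile $\nu(G)$, and all solutions of (A) have the same profile $\nu(h,g)$.*

**(b)** *At almost every $(h,g)$ for which (A) is solvable, the map $(h,g)\mapsto(x,y)$ is approximately differentiable. Restrict its derivative to $x^\perp\oplus y^\perp$ and set*

$$H=\begin{pmatrix}\kappa\,\partial_hx&\sqrt{\kappa\lambda}\,\partial_gx\\-\sqrt{\kappa\lambda}\,\partial_hy&I-\lambda\,\partial_gy\end{pmatrix}.$$

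*Then $H$ is symmetric and $0\preceq H\preceq I$.*

**(c)** *Given $(h,g)$, let $B$ be a sum of independent Bernoulli variables whose means are the eigenvalues of $H$. Put*

$$\rho(h,g)=\sqrt{2\pi}\,(\kappa+\lambda)\,\mathbb P(B=n-1\mid h,g),$$

*with $\rho=0$ when (A) is not solvable. Then, for every Borel function $\varphi\ge0$,*

$$\mathbb E\big[\varphi(\nu(G));\ \text{(P) has a nontrivial solution}\big]=\mathbb E\big[\varphi(\nu(h,g))\,\rho(h,g)\big].\tag{2}$$

An approximate derivative is a derivative taken along a set of Lebesgue density one. It equals the ordinary derivative whenever that exists.

In both problems the set of nontrivial solutions is the whole fibre $\pi^{-1}(\nu)$. Thus (2) gives the law of this set and of the optimal value. When the solution is unique, it gives the joint law of $(w,v,Gw,G^\top v)$.

**Corollary 2.**

**(i)** *If a Borel set of profiles has probability $\epsilon$ under (A), then its probability under (P) is at most*

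$$\sqrt{2\pi}\,\epsilon\,\big(\sqrt n+\sqrt d+2\sqrt{\log(1/\epsilon)}\big).$$

**(ii)** *Put $\mu=\operatorname{tr}H-(n-1)$ and $\sigma^2=\operatorname{tr}(H-H^2)$. If $\sigma>0$, then for an absolute constant $C$,*

$$\Big|\rho-\frac{\kappa+\lambda}{\sigma}e^{-\mu^2/(2\sigma^2)}\Big|\le C\,\frac{\kappa+\lambda}{\sigma^2}.\tag{3}$$

**(iii)** *Let $F=f(w)+|q|^2/2$, which describes a minimum variance filter with arbitrary convex penalty and constraints. The solutions $w$ of (A) are the minimizers of*

$$f(w)+\tfrac12(|g||w|-h\cdot w)_+^2$$

*with $0<h\cdot w<|g||w|$. The weight is $\rho=\sqrt{2\pi}(|g|+\lambda)\,\mathbb P(B_1=B_2\mid h,g)$. Here $B_1$ is the Bernoulli sum associated with $|g|\,\partial_hx$, and $B_2\sim\mathrm{Bin}(n-1,\lambda/|g|)$ is conditionally independent of it.*

*Proof.* (i) We have $\rho\le\sqrt{2\pi}(|g|+|h|)$. The function $|g|+|h|$ is $\sqrt2$-Lipschitz and has mean at most $\sqrt n+\sqrt d$. By Gaussian concentration and Jensen's inequality, conditioning on an event of probability $\epsilon$ raises its mean by at most $2\sqrt{\log(1/\epsilon)}$.

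(ii) Use the local limit theorem for Bernoulli sums [18]. It states that $\sup_k|\sigma\mathbb P(B=k)-\phi((k-\mathbb EB)/\sigma)|\le C/\sigma$, where $\phi$ is the standard normal density.

(iii) Here $v=q$, so (A) gives $y=g/|g|$, $\kappa=|g|$ and $|v|=|g||w|-h\cdot w$. What remains of (A) is the optimality condition of the stated problem. Since $\partial_hy=0$, symmetry makes $H$ block diagonal. Its second block is $(1-\lambda/|g|)I_{n-1}$. ∎

Part (i) transfers arbitrary events, with no need for a gap in the optimal value.

As a check on the constant, take $d=1$ in (iii) and constrain $w=1$. In (P), $|v|=|G|$ has the chi density $\chi_n$. In (A), $|v|=|g|-h$ and $\rho=\sqrt{2\pi}(|g|+h)(|v|/|g|)^{n-1}$. The weighted density of $|v|$ at $b$ is therefore $\chi_n(b)\int_0^\infty(b+2h)e^{-bh-h^2}dh=\chi_n(b)$.

## 3. Proof of Theorem 1

We parametrize both $G$ and $(h,g)$ by the profile of the solution, and compare the two Jacobians. This is in the spirit of the kinematic formulas for touching convex bodies [19].

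Write $m=d+n-1$, $Z=(w,q)$, $Z^*=(p,v)$, $a=|w|$ and $b=|v|$. For a profile, put $u=y\cdot\bar q=-x\cdot\bar p$. It solves (P) exactly when

$$Gx=\bar q,\qquad G^\top y=-\bar p,\tag{4}$$

and it solves (A) exactly when

$$h=\bar p+\kappa x,\qquad g=\bar q+\lambda y\qquad\text{for some }\kappa,\lambda>0\text{ with }\kappa-\lambda=u.\tag{5}$$

Since $Z\cdot Z^*=0$ on $\Gamma$, monotonicity of $\partial F$ says that any two points of $\Gamma$ satisfy

$$Z_1\cdot Z_2^*+Z_2\cdot Z_1^*\le0.\tag{6}$$

### Step 1. Uniqueness for (A)

For two solutions with the same $(h,g)$,

$$w_1\cdot p_2+q_1\cdot v_2=a_1b_2\big[\kappa_2(1-x_1\cdot x_2)+\lambda_1(1-y_1\cdot y_2)\big]\ge0 .$$

The same holds with the indices exchanged. By (6), $x_1=x_2$ and $y_1=y_2$, so the profiles agree.

### Step 2. Charts

**Claim.** Up to an $\mathcal H^m$-null set, $\pi(\Gamma)$ is a countable disjoint union of sets $\nu(K)$ with the following properties:

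- $K\subset\mathbb R^m$ is compact, and $s\mapsto(Z(s),Z^*(s))$ is $C^1$ near $K$.
- $\nu=\pi\circ(Z,Z^*)$ is injective on $K$.
- $c(s)(Z(s),Z^*(s))\in\Gamma$ for $s\in K$, where $c:K\to(0,\infty)$ is continuous.

Inequality (6) survives rescaling the two points by different positive constants. Hence, as in Minty's parametrization [20], any two points of the cone over $\Gamma$ satisfy

$$|Z_1-Z_2|^2+|Z_1^*-Z_2^*|^2\le|(Z_1+Z_1^*)-(Z_2+Z_2^*)|^2 .$$

The points of this cone with $|Z+Z^*|=1$ are therefore a Lipschitz image of a subset of the sphere $S^m$. Since $\Gamma$ is $\sigma$-compact, so is this subset, and the scale $c$ can be chosen Borel.

By the Whitney approximation theorem [21, 3.1.16] and Lusin's theorem, almost all of the subset is covered by compact pieces on which $c$ is continuous and the parametrization agrees with a $C^1$ map. The map $\pi$ is smooth and scale invariant. Points where $d\nu$ has rank below $m$ have null image, and elsewhere $\nu$ is locally injective. Subdividing and removing overlaps of images proves the claim.

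For a fixed profile, (4) leaves $(d-1)(n-1)=nd-m$ free coordinates and (5) leaves one. An $\mathcal H^m$-null set of profiles therefore accounts for Lebesgue-null sets of $G$ and of $(h,g)$. We may work in one chart, at a density point $s$ of $K$. Identities between $C^1$ functions that hold on $K$ can be differentiated there.

### Step 3. The tangent space

Let $P_x,P_y$ be the orthogonal projections onto $x^\perp,y^\perp$. Define linear maps on $\mathbb R^m$ by

$$\dot x=dx,\qquad\dot y=dy,\qquad\dot p=P_x\,d\bar p,\qquad\dot q=P_y\,d\bar q,$$

$$\omega=\bar p\cdot dx+y\cdot d\bar q=-(x\cdot d\bar p+\bar q\cdot dy).$$

Both Jacobians in Step 5 vanish when $\omega=0$. So assume $\omega\ne0$, and let $L=\ker\omega$.

**Claim.** The form $\mathfrak b(e,e')=\dot p(e)\cdot\dot x(e')+\dot y(e)\cdot\dot q(e')$ is symmetric and positive semidefinite on $L$.

Differentiating $Z=a(x,\bar q)$ and $Z^*=b(\bar p,y)$ gives $Z^*\cdot dZ=ab\,\omega$ and

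$$dZ^*(e)\cdot dZ(e')=ab\,\mathfrak b(e,e')+a\,db(e)\,\omega(e')-b\,da(e')\,\omega(e).$$

After a $C^1$ change of coordinates near $s$, the function $s'\mapsto Z^*(s)\cdot Z(s')$ is affine. It is then constant in the directions of $L$.

Take $e_1,\dots,e_k\in L$, with $e_{k+1}=e_1$. Because $s$ is a density point, there are points $s_t=s+o(t)$ such that every $s_t+te_i$ lies in $K$. Let $Z_i,Z_i^*,c_i$ be the values at these points. Cyclic monotonicity of $\partial F$ and $Z_i\cdot Z_i^*=0$ give

$$\sum_ic_ic_{i+1}\,Z_i^*\cdot Z_{i+1}\le0.$$

Since $Z^*(s)\cdot(Z_{i+1}-Z_i)=0$,

$$Z_i^*\cdot Z_{i+1}=(Z_i^*-Z^*(s))\cdot(Z_{i+1}-Z_i)=t^2ab\,\mathfrak b(e_i,e_{i+1}-e_i)+o(t^2).$$

Continuity of $c$ now gives $\sum_i\mathfrak b(e_i,e_{i+1}-e_i)\le0$. The cycle $(0,e)$ gives $\mathfrak b(e,e)\ge0$. Finely subdividing the triangle $(0,e,e')$ gives $\mathfrak b(e,e')-\mathfrak b(e',e)\le0$ in the limit. Exchanging $e$ and $e'$ proves the claim.

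### Step 4. Two determinants

The maps $C=(\dot p,\dot q)$ and $T=(\dot x,\dot y)$ send $L$ to $x^\perp\oplus y^\perp$, and both spaces have dimension $m-1$. For a linear map $G':x^\perp\to y^\perp$, define in orthonormal bases

$$P(\kappa,\lambda)=\det\big(C+\operatorname{diag}(\kappa I,\lambda I)T\big)=\sum_{j,k}p_{jk}\kappa^j\lambda^k,$$

$$\Delta(G')=\det(C+ST),\qquad S=\begin{pmatrix}0&G'^\top\\-G'&0\end{pmatrix}.$$

If $\ker C\cap\ker T\ne0$, both vanish identically. Otherwise $C+MT$ is invertible whenever $M+M^\top\succ0$. Indeed, $(C+MT)e=0$ implies $Te\cdot MTe=-\mathfrak b(e,e)\le0$, so $Te=Ce=0$.

These matrices $M$ form a convex set whose closure contains every $S$. With a suitable orientation we therefore have $P>0$ for $\kappa,\lambda>0$, and $\Delta\ge0$.

For standard Gaussian $G'$,

$$\mathbb E\,\Delta(G')=\sum_kk!\,p_{kk}.\tag{7}$$

This is a polynomial identity in $(C,T)$. It suffices to prove it for invertible $T$, and hence for $T=I$. Expand $\det(C+S)$ in minors of $S$ times complementary minors of $C$. The law of $S$ is invariant under conjugation by diagonal sign matrices, so nonprincipal minors have mean zero.

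A principal minor with $j$ indices in the first block and $k$ in the second vanishes unless $j=k$. In that case it is the square of a $k\times k$ Gaussian determinant, and has mean $k!$. The corresponding minor of $\operatorname{diag}(\kappa I,\lambda I)$ is $\kappa^j\lambda^k$. This proves (7).

### Step 5. Two changes of variables

Put $\gamma(s)=(2\pi)^{-m/2}\exp\{-(|\bar p|^2+|\bar q|^2-u^2)/2\}$.

*Primary problem.* The matrices satisfying (4) are

$$G=\bar qx^\top-y\bar p^\top-uyx^\top+G',\qquad G'=P_yGP_x.$$

They satisfy $\|G\|_F^2=|\bar p|^2+|\bar q|^2-u^2+\|G'\|_F^2$. Express $G'$ in local orthonormal frames. Differentiating (4) gives

$$P_x\,dG^\top y=-(\dot p+G'^\top\dot y),\qquad P_y\,dG\,x=\dot q-G'\dot x,\qquad y\cdot dG\,x=\omega .$$

Varying $G'$ changes only the remaining block, and does so isometrically. Hence $(s,G')\mapsto G$ has Jacobian $|\omega|\Delta(G')$. The area formula and (7) give

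$$\mathbb E\sum_{\nu\in\nu(K)\text{ solving (P)}}\varphi(\nu)=\int_K\varphi(\nu(s))\,\gamma(s)\,|\omega|\sum_kk!\,p_{kk}\,ds.\tag{8}$$

*Auxiliary problem.* Parametrize (5) by $(s,\lambda)$, with $\kappa=\lambda+u$ and $\lambda>\max(0,-u)$. Then $|h|^2+|g|^2=|\bar p|^2+|\bar q|^2-u^2+2\kappa\lambda$, and

$$P_x\,dh=\dot p+\kappa\dot x,\qquad P_y\,dg=\dot q+\lambda\dot y,$$

$$x\cdot dh=d\lambda-\bar p\cdot dx,\qquad y\cdot dg=d\lambda+y\cdot d\bar q.$$

The last two forms differ by $\omega$, so the Jacobian is $|\omega|P(\kappa,\lambda)$.

Points with zero Jacobian, and points where $s$ is not a density point, have null image. At all other points the inverse function theorem gives a local $C^1$ inverse. By Step 1, it recovers the solution profile on a set of density one. This proves approximate differentiability. For any measurable weight $\varrho\ge0$, the area formula gives

$$\mathbb E[\varphi(\nu)\varrho;\ \nu(h,g)\in\nu(K)]=\int_K\varphi\,\gamma\,|\omega|\int\frac{e^{-\kappa\lambda}}{\sqrt{2\pi}}P(\kappa,\lambda)\,\varrho\,d\lambda\,ds.\tag{9}$$

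### Step 6. The weight

By Step 5, a vector $(dh,dg)\in x^\perp\oplus y^\perp$ equals $(\dot p+\kappa\dot x,\ \dot q+\lambda\dot y)(e)$ for a unique $e\in L$. The derivative of $(x,y)$ in this direction is $Te$. Put $z(e)=(dh/\sqrt\kappa,\ dg/\sqrt\lambda)$. The definition of $H$ gives

$$Hz(e)=(\sqrt\kappa\,\dot x,\ \dot q/\sqrt\lambda)(e),\qquad(I-H)z(e)=(\dot p/\sqrt\kappa,\ \sqrt\lambda\,\dot y)(e).$$

Thus $(I-H)z(e)\cdot Hz(e')=\mathfrak b(e,e')$. By Step 3, $H-H^\top H$ is symmetric and positive semidefinite. So $H$ is symmetric and $H\succeq H^2$, which proves (b).

The same two formulas give

$$\mathbb E[t^B\mid h,g]=\det(I-H+tH)=t^{n-1}\,\frac{P(t\kappa,\lambda/t)}{P(\kappa,\lambda)}.$$

Hence $\mathbb P(B=n-1\mid h,g)=\sum_kp_{kk}(\kappa\lambda)^k/P(\kappa,\lambda)$.

Take $\varrho=\rho$ in (9). At fixed $u$, the product $\kappa\lambda$ increases from $0$ to $\infty$, with differential $(\kappa+\lambda)d\lambda$. The inner integral is therefore

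$$\int\sum_kp_{kk}(\kappa\lambda)^ke^{-\kappa\lambda}(\kappa+\lambda)\,d\lambda=\sum_kk!\,p_{kk}.$$

So (9) equals (8). Summing over charts proves (2), with a sum over all solving profiles on the left.

### Step 7. Uniqueness for (P)

Taking $\varphi=1$ shows that the number of solving profiles has finite mean. The solutions of (P), including trivial ones, form a product of a convex primal set and a convex dual set. Two linearly independent values of $w$, or of $v$, among nontrivial solutions would produce infinitely many profiles. So almost surely any two nontrivial solutions have $x_2=\pm x_1$ and $y_2=\pm y_1$.

Suppose $x_2=-x_1$. Then $F$ is constant on a segment of the line $\mathbb RZ_1$ with $0$ in its interior. Let $V=\operatorname{span}\partial F(0)$, a deterministic subspace. We get $Z_1\perp V$ and $Z_1^*\in\partial F(0)\subset V$. Hence

$$\operatorname{graph}G\cap V^\perp\ne0\qquad\text{and}\qquad(\operatorname{graph}G)^\perp\cap V\ne0.$$

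The graph of $G$ is then not in general position with respect to $V^\perp$, an event of probability zero. The same argument with $F^*$ excludes $y_2=-y_1$. By (4) the profiles agree, which completes the proof. ∎

## 4. Fluctuations of convex M-estimators

Consider

$$\min_w\ \sum_{l=1}^n\ell\big((Gw)_l/\sqrt n;\,\varepsilon_l\big)+\sum_{i=1}^df(w_i;\,\xi_i).\tag{10}$$

The functions $\ell,f$ are jointly measurable, and closed, proper and convex in their first argument. The marks $(\xi_i)$ and $(\varepsilon_l)$ are i.i.d. sequences, independent of each other and of $G$. We assume $d/n=\delta+o(n^{-1/2})$ with $\delta\in(0,\infty)$. We take $F$ to be $\sqrt n$ times the objective.

**Scalar model.** For $\theta=(\alpha,\beta,r,s)\in(0,\infty)^4$ and scalar standard Gaussians $h,g$, put

$$W_\theta=(r+\partial f(\cdot;\xi))^{-1}(\beta h),\qquad V_\theta=(s+\partial\ell^*(\cdot;\varepsilon))^{-1}(\alpha g),$$

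$$D_\theta=\frac r\beta\,\partial_hW_\theta\in[0,1],\qquad\tilde D_\theta=\frac s\alpha\,\partial_gV_\theta\in[0,1].$$

Where a derivative does not exist, use the upper right derivative.

For a formal sum $\phi=\phi_1(h,\xi)+\phi_2(g,\varepsilon)$, write

$$\langle\phi\rangle=\delta\,\mathbb E\phi_1+\mathbb E\phi_2,\qquad\langle\phi\rangle_n=\frac1n\sum_i\phi_1(h_i,\xi_i)+\frac1n\sum_l\phi_2(g_l,\varepsilon_l),$$

$$[\phi,\phi']=\delta\operatorname{Cov}(\phi_1,\phi_1')+\operatorname{Cov}(\phi_2,\phi_2'),\qquad\mathbb G_n\phi=\sqrt n(\langle\phi\rangle_n-\langle\phi\rangle).$$

The usual first-order equations [6, 7] are

$$\Psi(\theta):=\langle\psi_\theta\rangle-(\alpha^2,\beta^2,s\beta,r\alpha)=0,\qquad\psi_\theta=(W_\theta^2,\,V_\theta^2,\,hW_\theta,\,gV_\theta).\tag{11}$$

Call a family $\phi_\theta$ *stable* at $\theta_*$ if its components are square integrable at $\theta_*$ and, for some $C,c>0$, satisfy

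$$\mathbb E\sup_{|\theta'-\theta|\le t}|\phi_{\theta'}-\phi_\theta|^2\le Ct^c$$

for all $\theta$ near $\theta_*$ and all small $t$. This condition allows jumps. We omit the subscript $\theta$ when $\theta=\theta_*$.

**Assumptions.**

- **(H1)** Equation (11) has a solution $\theta_*\in(0,\infty)^4$ with $\mathbb EW^4+\mathbb EV^4<\infty$.
- **(H2)** $\sigma_*^2:=\langle D(1-D)\rangle+\langle\tilde D(1-\tilde D)\rangle>0$. This always holds for square loss.
- **(H3)** $D_\theta$ and $\tilde D_\theta$ are stable.

Consider a statistic of the solution,

$$S_n=\frac1n\sum_i\chi_1(w_i,p_i/\sqrt n,\xi_i)+\frac1n\sum_l\chi_2(v_l,q_l/\sqrt n,\varepsilon_l).$$

Its scalar version is $\phi_\theta=\chi_1(W_\theta,\beta h-rW_\theta,\xi)+\chi_2(V_\theta,\alpha g-sV_\theta,\varepsilon)$. Put $S(\theta)=\langle\phi_\theta\rangle$.

**Theorem 3.** *Assume (H1)–(H3). Then $J=\Psi'(\theta_*)$ is invertible, and with probability tending to one (10) has a unique primal–dual solution. If $\phi_\theta$ is stable and $S$ is differentiable at $\theta_*$, then*

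$$\sqrt n\,(S_n-S(\theta_*))\ \Rightarrow\ \mathcal N\Big(0,\ [\eta,\eta]-\frac{[\eta,\zeta]^2}{k_*^2}\Big),$$

*where, at $\theta_*$,*

$$\eta=\phi-S'J^{-1}\psi,\qquad\zeta=\Big(D-\frac r\beta hW\Big)-\Big(\tilde D-\frac s\alpha gV\Big),\qquad k_*=\frac{r\alpha}\beta+\frac{s\beta}\alpha .$$

Joint convergence of several statistics follows by linearity. The variance in Gordon's unweighted problem is $[\eta,\eta]$, so that problem generally overstates the fluctuations.

### Proof

**Step 1. Regularity.** The resolvent $\mathcal R_r=(r+\partial f)^{-1}$ is $1/r$-Lipschitz and satisfies

$$\mathcal R_{r'}(t)=\mathcal R_r\big(t-(r'-r)\mathcal R_{r'}(t)\big).$$

Near $\theta_*$, both $|W_\theta|$ and its Lipschitz constant in $\theta$ are therefore at most $C(|h|+|W|)$. The same argument applies to $V_\theta$. Wherever the resolvents are differentiable,

$$dW_\theta=\frac{D_\theta}r(h\,d\beta-W_\theta\,dr),\qquad dV_\theta=\frac{\tilde D_\theta}s(g\,d\alpha-V_\theta\,ds).\tag{12}$$

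Thus $\psi_\theta$ and $\zeta_\theta$ are stable, and $\Psi$ can be differentiated under the expectation. Gaussian integration by parts gives $\langle\zeta_\theta\rangle=0$ for all $\theta$ near $\theta_*$, and $\langle D\rangle=\langle\tilde D\rangle=rs$.

**Step 2. $J$ is invertible.** Let $(\dot\alpha,\dot\beta,\dot r,\dot s)\in\ker J$. Put

$$U=h\dot\beta-W\dot r,\qquad\tilde U=g\dot\alpha-V\dot s,\qquad\dot W=DU/r,\qquad\dot V=\tilde D\tilde U/s.$$

The kernel equations are

$$\langle W\dot W\rangle=\alpha\dot\alpha,\quad\langle V\dot V\rangle=\beta\dot\beta,\quad\langle h\dot W\rangle=s\dot\beta+\beta\dot s,\quad\langle g\dot V\rangle=r\dot\alpha+\alpha\dot r.$$

They imply

$$r\dot\alpha^2+s\dot\beta^2=\langle U\dot W\rangle+\langle\tilde U\dot V\rangle=r\langle\dot W^2\rangle+s\langle\dot V^2\rangle+\frac{\langle D(1-D)U^2\rangle}r+\frac{\langle\tilde D(1-\tilde D)\tilde U^2\rangle}s.$$

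By Cauchy–Schwarz, $\langle\dot W^2\rangle\ge\dot\alpha^2$ and $\langle\dot V^2\rangle\ge\dot\beta^2$. So the last two terms vanish, $\dot W=(\dot\alpha/\alpha)W$, and $\dot V=(\dot\beta/\beta)V$.

By (H2) and symmetry, assume that $\Omega=\{0<\tilde D<1\}$ has positive probability. On $\Omega$ we have $\tilde U=0$, hence $\dot V=0$. A Lipschitz function has zero derivative almost everywhere on its zero set. Therefore, almost surely on $\Omega$,

$$V\ne0\qquad\text{and}\qquad\partial_g\tilde U=\dot\alpha-\alpha\tilde D\dot s/s=0.$$

The first fact gives $\dot\beta=0$. The third kernel equation then gives $\dot s=s\dot\alpha/\alpha$. The second fact becomes $\dot\alpha(1-\tilde D)=0$, so $\dot\alpha=\dot s=0$. The fourth equation gives $\dot r=0$.

**Step 3. The auxiliary solution.** Let $\Psi_n$ be (11) with $\langle\cdot\rangle_n$ in place of $\langle\cdot\rangle$. Substituting in (A) shows that its solutions correspond bijectively to positive roots of $\Psi_n$, through

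$$w_i=W_\theta(h_i,\xi_i),\qquad v_l=V_\theta(g_l,\varepsilon_l),$$

$$|w|=\sqrt n\,\alpha,\qquad|v|=\sqrt n\,\beta,\qquad\kappa=\sqrt n\,\frac{r\alpha}\beta,\qquad\lambda=\sqrt n\,\frac{s\beta}\alpha.\tag{13}$$

By (12), (H3), dominated convergence and the law of large numbers, there is a fixed ball $\mathcal B$ about $\theta_*$, of radius $t_0$, such that the event

$$\mathcal E_n=\Big\{\|J^{-1}\Psi_n'-I\|\le\tfrac12\text{ a.e. on }\mathcal B,\quad|J^{-1}\Psi_n(\theta_*)|<t_0/2\Big\}$$

has probability tending to one. On $\mathcal E_n$, the map $\theta\mapsto\theta-J^{-1}\Psi_n(\theta)$ contracts $\mathcal B$ into its interior. So $\Psi_n$ has a unique root $\hat\theta$ in $\mathcal B$, and $\hat\theta-\theta_*=O_P(n^{-1/2})$.

A fibre of $\pi$ is connected. Indeed, it is the set of $(a,b)\in(0,\infty)^2$ where the nonnegative convex function $F(a(x,\bar q))+F^*(b(\bar p,y))$ vanishes. Since the root is isolated, its fibre is a single point.

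Stable families have polynomial bracketing numbers, so their empirical processes are asymptotically equicontinuous [22, Theorem 19.5 and Lemma 19.24]. It follows that $\sqrt n(\hat\theta-\theta_*)=-J^{-1}\mathbb G_n\psi+o_P(1)$. Hence, in (A),

$$\sqrt n(S_n-S(\theta_*))=\mathbb G_n\eta+o_P(1).\tag{14}$$

**Step 4. The weight.** Fix the marks. By the contraction estimate, $\hat\theta$ is a locally Lipschitz function of $(h,g)\in\mathcal E_n$. Extend it locally to a Lipschitz function and define $w,v$ from this extension. All three are then differentiable almost everywhere.

Consider directions $(dh,dg)\in x^\perp\oplus y^\perp$ with $d\hat\theta=0$. They form a subspace of codimension at most six. Along them $\hat\theta$ is constant to first order, so $dw_i=(\beta/r)D_i\,dh_i$ and $dv_l=(\alpha/s)\tilde D_l\,dg_l$, with all quantities evaluated at $\hat\theta$. By (13),

$$\kappa\,dx_i=D_i\,dh_i,\qquad\lambda\,dy_l=\tilde D_l\,dg_l.$$

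Thus $H$, extended by zero, differs from $\operatorname{diag}(D_i,\,1-\tilde D_l)$ by a matrix of rank at most six. Both matrices have norm at most one, so

$$\frac{\sigma^2}n\to\sigma_*^2\ \text{ in probability},\qquad\mu=\sum_iD_i-\sum_l\tilde D_l+O(1)=n\langle\zeta_{\hat\theta}\rangle_n+O(1).$$

The last equality holds because $(r/\beta)\langle hW_\theta\rangle_n=rs=(s/\alpha)\langle gV_\theta\rangle_n$ at a root. Equicontinuity now gives $\mu/\sqrt n=\mathbb G_n\zeta+o_P(1)$. Also $(\kappa+\lambda)/\sqrt n\to k_*$.

By (3), (14) and the classical CLT, in (A) we have

$$\big(\sqrt n(S_n-S(\theta_*)),\ \rho\big)\Rightarrow(Y_\eta,\ \rho_\infty),\qquad\rho_\infty=\frac{k_*}{\sigma_*}e^{-Y_\zeta^2/(2\sigma_*^2)},$$

where $(Y_\eta,Y_\zeta)$ is centered Gaussian with covariance given by $[\cdot,\cdot]$.

**Step 5. Transfer to (P).** For a Lipschitz function $A$ of a standard Gaussian $h$, the second-order Stein identity [23] states that $\mathbb E(A'-hA)^2=\mathbb EA^2+\mathbb EA'^2$. Apply it conditionally on the marks:

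$$[\zeta,\zeta]=\frac{r^2\alpha^2}{\beta^2}+\langle D^2\rangle+\frac{s^2\beta^2}{\alpha^2}+\langle\tilde D^2\rangle.$$

Since $\langle D\rangle=\langle\tilde D\rangle=rs$, we get $[\zeta,\zeta]+\sigma_*^2=k_*^2$. Therefore $\mathbb E\rho_\infty=1$.

Theorem 1, applied conditionally on the marks, gives $\mathbb E\rho\le1$. By Fatou's lemma $\mathbb E\rho\to1$, so the weights are uniformly integrable.

By (2), with probability tending to one (P) has exactly one nontrivial solution. Convexity of the solution set then excludes any other solution. Also by (2), the limit law of the statistic in (P) is the law of $Y_\eta$ weighted by $\rho_\infty$. This is the conditional law of $Y_\eta$ given $Y_\zeta+\sigma_*Y_0=0$, where $Y_0$ is an independent standard Gaussian. It is centered Gaussian with variance $[\eta,\eta]-[\eta,\zeta]^2/k_*^2$. ∎

## 5. The Lasso

Let $X=G/\sqrt n$ and $\mathbf y=X\xi+\varepsilon$. The coefficients $\xi_i$ are i.i.d. with $0<\mathbb E\xi^2<\infty$, and the noise is i.i.d. $N(0,\varsigma^2)$ with $\varsigma>0$. For $\gamma>0$, let

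$$\hat\xi=\arg\min_b\ \tfrac12|\mathbf y-Xb|^2+\gamma\|b\|_1.$$

Writing $\operatorname{soft}(\cdot;\vartheta)$ for soft thresholding, define

$$W=\operatorname{soft}(\xi+\tau h;\vartheta)-\xi,\qquad R(\tau,\vartheta)=\delta\,\mathbb EW^2,\qquad N(\tau,\vartheta)=\delta\,\mathbb P(|\xi+\tau h|>\vartheta).$$

Bayati and Montanari [6] show that the equations $\tau^2=\varsigma^2+R$ and $\gamma=\vartheta(1-N)$ have a positive solution, and that $|\hat\xi-\xi|^2/n\to R$. At that solution, with subscripts denoting partial derivatives, put

$$c=\frac{\vartheta R_\vartheta}{1-N-\vartheta N_\vartheta},\qquad\Lambda=\frac{R_\tau+cN_\tau}{2\tau}.$$

The denominator of $c$ is positive because $N<1$ and $N_\vartheta<0$.

**Corollary 4.** *For all $\delta,\gamma,\varsigma>0$, we have $\Lambda\ne1$ and*

$$\sqrt n\,\Big(\frac{|\hat\xi-\xi|^2}n-R\Big)\Rightarrow\mathcal N(0,\mathsf v),$$

$$\mathsf v=\frac{\delta\operatorname{Var}(W^2+c\,hW/\tau)+2\tau^4\Lambda^2-(2\tau^2\Lambda+c)^2-c^2R/\tau^2}{(1-\Lambda)^2}.$$

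*The risk, the fraction of selected variables and the false discovery proportion are jointly asymptotically normal at scale $n^{-1/2}$.*

*Proof.* Take $w=b-\xi$, $f(w;\xi)=\gamma|w+\xi|$ and $\ell(t;\varepsilon)=(t-\varepsilon)^2/2$. Then $\tau=\beta/r$, $\vartheta=\gamma/r$, and $V=e/(1+s)$ with $e=\alpha g-\varepsilon$. Equation (11) holds at

$$r=1-N,\qquad s=N/r,\qquad\beta=\tau r,\qquad\alpha^2=R.$$

The bound $|W|\le\tau|h|+\vartheta$ gives (H1), and $\tilde D=s/(1+s)$ gives (H2).

Changing $\theta$ by at most $t$ changes $D_\theta$, or the selection indicator, only if $\big||\xi+\tau h|-\vartheta\big|\le Ct(1+|h|)$. This event has probability $O(\sqrt t)$. So (H3) holds, and the indicators of selection and of false selection are stable. Their means are smooth in $\theta$. Theorem 3 and the delta method give joint normality.

It remains to compute $\mathsf v$. Put $A=ge/\alpha$. The equations $\Psi_n=0$ read

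$$\alpha^2=\langle W_\theta^2\rangle_n,\qquad\tau^2\langle A\rangle_n^2=\langle e^2\rangle_n,\qquad\gamma/\vartheta=\langle A\rangle_n-\langle hW_\theta\rangle_n/\tau,$$

together with $r(1+s)=\langle A\rangle_n$, which determines $s$. The influence functions $\eta,\dot\tau,\dot\vartheta$ of $\alpha^2,\tau,\vartheta$ therefore satisfy, up to additive constants,

$$\eta=R_\tau\dot\tau+R_\vartheta\dot\vartheta+W^2,\qquad2\tau\dot\tau=\eta+e^2-2\tau^2A,\qquad(r/\vartheta-N_\vartheta)\dot\vartheta=N_\tau\dot\tau+hW/\tau-A.$$

With $U=W^2+c\,hW/\tau$ and $c'=2\tau^2\Lambda+c$, elimination gives

$$(1-\Lambda)\eta=U+\Lambda e^2-c'A.$$

Invertibility of $J$ forces $\Lambda\ne1$.

Up to a constant, $\zeta=(D-hW/\tau)+NA$. Also $k_*=\alpha/\tau+N\tau/\alpha$, and

$$\operatorname{Var}e^2=2\tau^4,\qquad\operatorname{Cov}(e^2,A)=2\tau^2,\qquad\operatorname{Var}A=1+\tau^2/\alpha^2.$$

We have $DW=(\tau\partial_\tau+\vartheta\partial_\vartheta)W$ and $\langle hW\rangle=\tau N$. Integration by parts then gives

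$$[U,\,D-hW/\tau]=-2\langle DW^2\rangle-\frac c\tau\langle hDW\rangle-\frac{c\alpha^2}{\tau^2}=-c'-\frac{c\alpha^2}{\tau^2}.$$

Consequently,

$$(1-\Lambda)[\eta,\zeta]=-k_*\,(c'\tau/\alpha+c\alpha/\tau),$$

$$(1-\Lambda)^2[\eta,\eta]=\delta\operatorname{Var}U+2\tau^4\Lambda^2-4\tau^2\Lambda c'+c'^2(1+\tau^2/\alpha^2).$$

Substituting in Theorem 3 gives $\mathsf v$. ∎

Least squares provides a check. There $\vartheta=c=0$ and $\Lambda=\delta<1$, so the formula gives $\mathsf v=2\delta\varsigma^4/(1-\delta)^3$. This agrees with the exact law $\varsigma^2\chi^2_d/\chi^2_{n-d+1}$ of the risk. Gordon's problem without the weight would give the incorrect value $(6\delta-2\delta^2)\varsigma^4/(1-\delta)^4$.

## 6. The exact law of the complex loaded MVDR filter

Let $\hat\Sigma$ be the sample covariance of $n\ge1$ independent $\mathcal{CN}(0,\Sigma)$ snapshots in $\mathbb C^d$, where $d\ge2$ and $\Sigma\succ0$. For a steering vector $\mathbf s\neq0$ and loading $\alpha>0$, put

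$$e=\frac{\Sigma^{-1/2}\mathbf s}{|\Sigma^{-1/2}\mathbf s|},\qquad D=n\alpha\,\Sigma^{-1}.$$

Let $x\in\mathbb{CP}^{d-1}$ be the direction of the whitened filter $\Sigma^{1/2}(\hat\Sigma+\alpha I)^{-1}\mathbf s$, represented by a unit vector. Put $\varrho=|e^*x|^2$. The supervised SNR of [2] is $\varrho\,\mathbf s^*\Sigma^{-1}\mathbf s$. When $\Sigma$ includes the signal, the unsupervised SNR is $\big((\varrho\,\mathbf s^*\Sigma^{-1}\mathbf s)^{-1}-1\big)^{-1}$.

For $t>0$, define

$$c=\frac{t+x^*Dx}\varrho,\qquad\zeta=\frac{P_x(c\,ee^*-D)x}{\sqrt t},\qquad A=P_x(D-c\,ee^*+\zeta\zeta^*)\big|_{x^\perp}.$$

Write $\det(A+zI)=\sum_ja_jz^j$, with $a_{-1}=a_d=0$. Let $(n)_k=n(n-1)\cdots(n-k+1)$.

**Theorem 5.** *With respect to the uniform probability measure on $\mathbb{CP}^{d-1}$, the direction $x$ has density*

$$\frac1{(d-1)!\,(n-1)!}\int_0^\infty t^{n-d}e^{-t-|\zeta|^2}\sum_{0\le k\le j\le d-1}(j-k+1)(n-1)_j(n)_k\,(a_ja_k-a_{j+1}a_{k-1})\,dt .$$

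*Proof.* Let $G$ now be standard complex Gaussian, and put $S=G^*G+D$. Then $x\propto S^{-1}e$. Write $x=\sqrt\varrho\,(e+z)$ with $z\in e^\perp$. The vector $z$ is the unique zero of $\Phi(G,z)=P_eS(e+z)$. Almost surely $Gx\ne0$ at this zero, since otherwise $GD^{-1}e=0$.

Fix $z$. With $q=Gx$ and $t=|q|^2$, decompose

$$G=qx^*+t^{-1/2}q\,\zeta^*+G',\qquad G'x=0,\quad q^*G'=0.$$

Then $t\sim\mathrm{Gamma}(n)$, the vector $\zeta$ is standard complex Gaussian on $x^\perp$, and $W'=G'^*G'$ is complex Wishart on $x^\perp$ with $n-1$ degrees of freedom. These three variables are independent.

We have $Sx=tx+\sqrt t\,\zeta+Dx$. The equation $\Phi=0$ says that $Sx=c\,ee^*x$, which fixes $\zeta$ at the value defined above. The real Jacobian of $\Phi$ in $\zeta$ is $(t/\varrho)^{d-1}\varrho$.

The real Jacobian of $\Phi$ in $z$ is $\det(P_eS|_{e^\perp})^2$. At a zero, $x^*Sx=c\varrho$ and $e^*S^{-1}e=1/c$, and the Schur complement of $S$ on $x^\perp$ is $A+W'$. Hence

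$$\det(P_eS|_{e^\perp})=(e^*S^{-1}e)\det S=\varrho\det(A+W').$$

By the coarea formula, $z$ has Lebesgue density

$$\frac{\varrho^d}{\pi^{d-1}(n-1)!}\int_0^\infty t^{n-d}e^{-t-|\zeta|^2}\,\mathbb E\det(A+W')^2\,dt.$$

The uniform measure has density $(d-1)!\,\pi^{1-d}\varrho^d$ in these coordinates. It remains to evaluate the expectation, and by continuity we may take $A$ invertible.

The dual Cauchy identity gives $\det(I+M)^2=\sum_{j\ge k}(j-k+1)s_\mu(M)$, where the partition $\mu$ has two columns of lengths $j$ and $k$. Its Schur function is $s_\mu=\mathsf e_j\mathsf e_k-\mathsf e_{j+1}\mathsf e_{k-1}$, in terms of the elementary symmetric functions $\mathsf e_j$. The complex Wishart moment formula [24] states that

$$\mathbb E\,s_\mu(MW')=s_\mu(M)\prod_{(i,l)\in\mu}(n-1+l-i).$$

For these partitions the product equals $(n-1)_j(n)_k$. Take $M=A^{-1}$ and use $\det(A)\,\mathsf e_j(A^{-1})=a_j$. ∎

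For $D=0$ and $n\ge d$, we have $A=0$ and $t+|\zeta|^2=t/\varrho$. The density is then proportional to $\varrho^{\,n-d+1}$, so $\varrho\sim\mathrm{Beta}(n-d+2,\,d-1)$. This is the law of Reed, Mallett and Brennan.
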